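\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\NA}{\overline{\mathrm{NA}}}

\title{Rational curves on weakly pseudoconvex K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15, 32J27, 14E30, 32U05}
\keywords{rational curves, cone theorem, weakly pseudoconvex manifolds, adjoint classes, minimal singularities, holomorphic discs}

\begin{document}

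\begin{abstract}
Let $(X,\omega)$ be a K\"ahler manifold of dimension $n$ with a smooth plurisubharmonic exhaustion. We prove that $K_X$ is pseudoeffective if and only if $X$ is not uniruled, that Mori's cone theorem holds on $X$, and that $K_X+\omega$ is a K\"ahler class as soon as it is positive on rational curves. Neither compactness nor a positive line bundle is required. These statements follow from a formula for the minimal singularities of $K_X+\omega$: up to a locally bounded error, they are computed by holomorphic discs of area at most $n+1+\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

On a projective manifold, every lack of positivity of the canonical bundle is caused by rational curves \cite{Mor82, MM86, BDPP13}. The same is now known for compact K\"ahler manifolds.

\begin{theorem}\label{thmcompact} \cite{CH20, Ou25}
Let $X$ be a compact K\"ahler manifold. If $K_X$ is not pseudoeffective, then $X$ is uniruled. If $K_X$ is not nef, then $X$ contains a $K_X$-negative rational curve.
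\end{theorem}

Cao and H\"oring reduced the second statement to the first, which was then proved by Ou. The cone theorem \cite{HP24} and the transcendental base point free theorem \cite{HX26} followed. Li, Sun, Wang and Zhou \cite{LSWZ26} gave another proof of Theorem \ref{thmcompact}, with optimal degree bounds.

For positivity questions the natural class of manifolds is larger. One calls $X$ \emph{weakly pseudoconvex}, or weakly $1$-complete, if it has a smooth plurisubharmonic exhaustion $\psi: X \to [0,\infty)$. This is the setting of the vanishing theorems. It includes compact manifolds, Stein manifolds and manifolds that are proper over a Stein space, as well as many open manifolds without nonconstant holomorphic functions. Mori theory is available for projective morphisms of analytic spaces \cite{Nak87, Fuj22}, and Takayama \cite{Tak98} showed that a weakly pseudoconvex manifold with negative canonical bundle is holomorphically convex. Both rely on a positive line bundle. This leaves the following

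\begin{question}
Do rational curves control the positivity of the canonical bundle on every weakly pseudoconvex K\"ahler manifold?
\end{question}

We show that they do. A \emph{rational cycle} is a nonzero finite sum of rational curves with positive integer coefficients.

\begin{theorem}\label{thmmain}
Let $(X,\omega)$ be a weakly pseudoconvex K\"ahler manifold of dimension $n$. Let $\Sigma \subset X$ be the union of the connected rational cycles $\Gamma$ such that
$$
\omega\cdot\Gamma \le n+1 \qquad\text{and}\qquad (K_X+\omega)\cdot\Gamma<0 .
$$
Then $\Sigma$ is closed. If $\Sigma\neq X$, the class $K_X+\omega$ contains a closed positive current on $X$ whose potentials are locally bounded on $X\setminus\Sigma$.
\end{theorem}

The basic results of Mori theory are consequences of this statement. On a noncompact manifold, nefness and pseudoeffectivity are understood on relatively compact subsets (Definition \ref{defpositivity}).

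\begin{corollary}\label{corbdpp}
Let $(X,\omega)$ be as in Theorem \ref{thmmain}.
\begin{enumerate}[\rm (a)]
\item $K_X$ is pseudoeffective if and only if $X$ is not uniruled.
\item Let $C\subset X$ be an irreducible compact curve with $K_X\cdot C<0$. Then every point of $C$ lies on a rational curve $R$ with
$\omega\cdot R\le (n+1)\,\dfrac{\omega\cdot C}{-K_X\cdot C}$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{corkaehler}
Let $(X,\omega)$ be as in Theorem \ref{thmmain} and set $\alpha:=K_X+\omega$. Suppose that $\alpha\cdot C\ge 0$ for every rational curve $C$ with $\omega\cdot C\le n+1$. Let $Z$ be the union of those among these curves for which $\alpha\cdot C=0$.
\begin{enumerate}[\rm (a)]
\item The class $\alpha$ contains a closed positive current with locally bounded potentials. In particular it is nef.
\item If $Z\ne X$, then on every relatively compact open set $\alpha$ contains a K\"ahler current whose potentials are locally bounded outside $Z$.
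\item If $Z=\emptyset$, then $\alpha$ contains a K\"ahler form on $X$.
\end{enumerate}
\end{corollary}

Write $X_c:=\{\psi\le c\}$, and let $\NA(X_c)$ be the generalised Mori cone of this compact set (Definition \ref{defcone}).

\begin{corollary}[Cone theorem]\label{corcone}
Let $(X,\omega)$ be as in Theorem \ref{thmmain}. For every $c$ there are finitely many rational curves $C_i\subset X_c$ with $0<-K_X\cdot C_i\le n+1$ such that
$$
\NA(X_c)=\NA(X_c)_{K_X+\omega\ge 0}+\sum_i \R^+[C_i].
$$
\end{corollary}

For compact $X$ these corollaries follow from the works quoted above, and our proof does not use that case. We do not prove a contraction theorem: whether the class in Corollary \ref{corkaehler} is the pull-back of a K\"ahler class under a proper map is left open for noncompact $X$.

\subsection{The strategy}

The argument of \cite{CH20} is an induction over compact subvarieties. It starts from the theorems of Demailly--P\u aun \cite{DP04} and Collins--Tosatti \cite{CT15}, by which any lack of positivity is visible on such a subvariety. The first example below shows that this starting point is lost in our setting. The second shows that some convexity is necessary.

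\begin{example}
(a) (After Grauert.) Take a complex torus of dimension two without curves, and a real subtorus $S$ of dimension three. Let $X\simeq S\times(-r,r)$ be a neighbourhood of $S$, where the second coordinate $t$ is locally $\R$-affine. Then $-\log(1-t^2/r^2)$ is a plurisubharmonic exhaustion, and $X$ has no compact subvariety of positive dimension. The complex lines tangent to $S$ define a closed positive current with compact support. Hence the opposite of a K\"ahler class is not nef, and no compact subvariety detects this.

(b) Let $X\subset\PP^2$ be a tubular neighbourhood of a smooth cubic $C$. Then $K_X\cdot C<0$. Since $X$ is K\"ahler and $\pi_2(X)=0$, it contains no rational curve.
\end{example}

We therefore test positivity on holomorphic discs $f:\Delta\to X$. Let $\rho$ be the Ricci form of $\omega$, so that $\theta:=\omega-\rho$ represents $K_X+\omega$, and set
$$
T_\theta(f):=\int_\Delta\log\frac{1}{|z|^2}\, f^*\theta .
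$$
By the theory of Poletsky, the infimum of $T_\theta$ over the discs with a given centre is a potential of a positive current in $K_X+\omega$, unless it is identically $-\infty$. The difficulty is that this infimum involves discs of arbitrarily large area. We show that discs of area slightly larger than $n+1$ are enough. For those, Gromov's compactness theorem applies, and $T_\theta$ can only tend to $-\infty$ if a $(K_X+\omega)$-negative rational cycle appears at the centre.

\subsection{Minimal singularities}

For $A>0$ and $x\in X$ we define
$$
m_A(x):=\inf\Big\{T_\theta(f)\ \Big|\ f(0)=x,\ \int_\Delta f^*\omega\le A,\ \psi\circ f\le\psi(x)+1 \text{ on } \Delta\Big\}\in[-\infty,0],
$$
where $f$ is holomorphic near the closed unit disc. Theorem \ref{thmmain} is deduced from the following formula.

\begin{theorem}\label{thmformula}
Let $(X,\omega)$ be as in Theorem \ref{thmmain}. The class $K_X+\omega$ contains a closed positive current if and only if $m_A\not\equiv-\infty$ for some $A>n+1$. In this case there is a $\theta$-psh function $\varphi$ on $X$ with the following properties.
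\begin{enumerate}[\rm (a)]
\item For every $A>n+1$ and every compact set $Y\subset X$ there is a constant $C$ such that $m_A-C\le\varphi\le m_A+C$ on $Y$.
\item For $x \in X$, let $F_x$ be the union of $\{x\}$ and of the connected rational cycles $\Gamma$ through $x$ with $\omega\cdot\Gamma\le n+1$. If $v$ is $\theta$-psh on some neighbourhood of $F_x$, then $v\le\varphi+O(1)$ near $x$.
\end{enumerate}
\end{theorem}

Part (b) is a local-to-global principle: the singularities that an adjoint class is forced to have at $x$ are already forced in an arbitrarily small neighbourhood of $F_x$. To our knowledge, (a) and (b) are new even for projective manifolds.

\subsection{Reduction of the area}

The technical core of the paper is Theorem \ref{thmreduction}. It replaces an arbitrary disc by a disc of area at most $A$ with the same centre, at a bounded cost. We obtain the new disc from a variational problem, following a method developed recently for compact manifolds.

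Du, Guo and Xie \cite{DGX26} constructed rational curves on Fano manifolds by varying discs along holomorphic frames that are unitary on the boundary; the count that gives $n+1$ is theirs. The use of an area penalty, the comparison with dilated discs and the passage to canonical potentials through disc envelopes appear in \cite{OAI26}. The closest work is \cite{LSWZ26}, where the unboundedness of a disc functional at a point of a compact K\"ahler manifold is shown to give a rational curve through that point. From it we take the Green energy as a device against bubbling, and the use of Forstneri\v c's theorem \cite{For07} to construct families of discs.

Two further ideas are needed. First, the discs must stay in $\{\psi<c\}$, so we add a barrier $\Lambda B$ to the functional. Its Hessian is unbounded, and we compensate by multiplying the variations with an outer function. The loss is at most $2nB$, with a coefficient \emph{independent of $\Lambda$}, so the barrier absorbs it for large $\Lambda$. Second, Theorem \ref{thmformula} requires a bounded additive error. For this we add a bounded concave penalty at every scale. It changes the functional by at most $2$, yet its second variation controls the Ricci curvature of the extremal disc at all scales at once.

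\section{Notation and terminology}

We refer to \cite{Dem} for currents and psh functions. Throughout the paper $(X,\omega)$ is a connected K\"ahler manifold of dimension $n\ge1$ with a smooth psh exhaustion $\psi\ge0$; for compact $X$ one takes $\psi=0$. The metric need not be complete. Note that $\psi$ is constant on every connected rational cycle. We call $X$ uniruled if each of its points lies on a rational curve.

We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For $\eta=\frac{i}{2\pi}\sum\eta_{j\bar k}\,dz_j\wedge d\bar z_k$ we write $\eta(\xi)=\sum\eta_{j\bar k}\xi_j\bar\xi_k$, and $|\xi|^2=\omega(\xi)$. Thus $\rho=-dd^c\log\det(\omega_{j\bar k})$ and $\theta=\omega-\rho$. Classes are taken in Bott--Chern cohomology. An $\eta$-psh function is a quasi-psh function $v \in L^1_{loc}$ with $\eta+dd^cv\ge0$.

\begin{definition}\label{defpositivity}
The class of a smooth closed real $(1,1)$-form $\eta$ is pseudoeffective (resp. nef) if for every $\varepsilon>0$, every relatively compact open set carries an $(\eta+\varepsilon\omega)$-psh function (resp. a smooth one).
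\end{definition}

\begin{definition}\label{defcone}
Let $N_1(X)$ be the dual of the space of smooth closed real $(1,1)$-forms on $X$, with the weak topology. We denote by $\NA(X_c)\subset N_1(X)$ the cone of classes of positive $dd^c$-closed currents of bidimension $(1,1)$ supported in $X_c$.
\end{definition}

Let $\Delta$ be the unit disc and $d\lambda$ the Lebesgue measure divided by $\pi$. For $s\ge0$ we set $\Delta_s:=\{|z|^2<e^{-s}\}$, and we denote by $M_sv$ the mean value of $v$ on $\partial\Delta_s$. For smooth $v$ and $0<s<s'\le\infty$, Jensen's formula reads
\begin{equation}\label{jensen}
M_sv-M_{s'}v=\int_s^{s'}\Big(\int_{\Delta_\tau}dd^cv\Big)d\tau,\qquad M_\infty v:=v(0).
\end{equation}
A \emph{disc} is a holomorphic map $f:\Delta\to X$ with relatively compact image and finite area. It is a \emph{closed disc in} an open set $U$ if it extends holomorphically to a map from a neighbourhood of $\overline\Delta$ to $U$. We have $f^*\omega=|f'|^2d\lambda$. For a smooth closed real $(1,1)$-form $\eta$ we put
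$$
a_\eta(f,s):=\int_{\Delta_s}f^*\eta,\qquad
T^s_\eta(f):=\int_0^s a_\eta(f,\tau)\,d\tau,\qquad
T_\eta(f):=T^\infty_\eta(f).
$$
By Fubini's theorem this agrees with the definition in the introduction. We omit the index $\eta$ when $\eta=\omega$, and $a(f):=a(f,0)$ is the area. The dilated disc $f_s(z):=f(e^{-s/2}z)$ satisfies
\begin{equation}\label{dilate}
T_\eta(f_s)=T_\eta(f)-T^s_\eta(f),\qquad a(f_s)=a(f,s)\le T^s(f)/s .
\end{equation}
If $v$ is $\eta$-psh near the image of a closed disc $f$, then
\begin{equation}\label{submean}
v(f(0))\le T_\eta(f)+M_0(v\circ f).
\end{equation}
The converse is the following form of the theorem of Poletsky and Rosay.

\begin{theorem}\label{thmenvelope} \cite[Thm.1.1]{Mag11}, \cite[Thm.1.2]{LSWZ26}
Let $U$ be a connected complex manifold, and let $\eta$ be the difference of two smooth closed semipositive $(1,1)$-forms on $U$. Then the function
$$
x\mapsto\inf\{T_\eta(f)\mid f \text{ is a closed disc in } U,\ f(0)=x\}
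$$
is $\eta$-psh or identically $-\infty$.
\end{theorem}

We also recall Gromov's compactness theorem.

\begin{theorem}\label{thmgromov} \cite{IS00}, \cite[Ch.4, 5]{MS12}
Let $Y\subset X$ be compact.
\begin{enumerate}[\rm (a)]
\item There are $e_0,C>0$ such that a holomorphic map $f$ from a disc of radius $r$ to $Y$, of area $e\le e_0$, satisfies $|f'|^2\le Ce/r^2$ at the centre.
\item Let $f_j:\Delta\to Y$ be discs of bounded area. After passing to a subsequence there are a disc $f$, a finite set $S\subset\Delta$ and connected rational cycles $\Gamma_p\subset Y$ through $f(p)$, for $p\in S$, with the following properties. The $f_j$ converge to $f$ locally uniformly on $\Delta\setminus S$. If $z_j\to p\in S$, the limit points of $f_j(z_j)$ lie on $\Gamma_p$. For every smooth $2$-form $\eta$, the measures $f_j^*\eta$ converge weakly on $\Delta$ to $f^*\eta+\sum_p\big(\int_{\Gamma_p}\eta\big)\delta_p$.
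\item The connected rational cycles in $Y$ of area at most $A$ represent finitely many classes in $H_2(X,\R)$. Every sequence of such cycles has a subsequence that converges to such a cycle, as currents and as compact sets.
\end{enumerate}
\end{theorem}

By (c), the sets $\Sigma$ and $Z$ of the introduction are closed, and $F_x$ is compact. It also follows that for every compact $Y$ there is an $A>n+1$ such that
\begin{equation}\label{gap}
\text{no connected rational cycle in $Y$ has area in } (n+1,A].
\end{equation}

\section{Discs of bounded area}

In this section we fix a compact set $Y\subset X$ and a number $A>0$. All discs have their image in $Y$ and area at most $A$.

\begin{lemma}\label{lemshrink}
Let $x\in Y$. Let $W$ be an open set containing $x$ and all connected rational cycles through $x$ of area at most $A$. Then there are a neighbourhood $V$ of $x$ and $s_0>0$ such that $f(\overline\Delta_{s_0})\subset W$ for every disc $f$ with $f(0)\in V$.

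In particular there is an $s_0>0$ such that $\psi\circ f\le\psi(f(0))+1$ on $\Delta_{s_0}$ for every disc $f$.
\end{lemma}

\begin{proof}
Otherwise there are discs $f_j$ and points $z_j\to0$ with $f_j(0)\to x$ and $f_j(z_j)\notin W$. Apply Theorem \ref{thmgromov}(b). If $0\notin S$, then $f_j(z_j)\to x$. If $0\in S$, then $\Gamma_0$ has area at most $A$ and contains $x$ and the limit points of $f_j(z_j)$. Both cases are impossible.

For the last statement take $W=\{\psi<\psi(x)+\frac12\}$, shrink $V$ so that $\psi>\psi(x)-\frac12$ on $V$, and cover $Y$ by finitely many such $V$.
\end{proof}

\begin{proposition}\label{propbounded}
Let $Y_0\subset Y$ be compact. Suppose that $\theta\cdot\Gamma\ge0$ for every connected rational cycle $\Gamma\subset Y$ of area at most $A$ that meets $Y_0$. Then $T_\theta$ is bounded below on the discs with centre in $Y_0$.
\end{proposition}

\begin{proof}
We claim that there is an $N\ge1$ such that, for every disc $f$ with $f(0)\in Y_0$ and every $s\ge N$,
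\begin{equation}\label{neck}
a(f,s-N)-a(f,s+N)\le\tfrac1N\ \Longrightarrow\ a_\theta(f,s)\ge-N\big(a(f,s-1)-a(f,s+1)\big).
\end{equation}
Let us first see that this suffices. The function $a(f,\cdot)$ is nonincreasing and bounded by $A$, so
$$
\int_L^\infty\big(a(f,s-L)-a(f,s+L)\big)ds\le2LA\qquad\text{for every } L>0.
$$
With $L=N$ we see that \eqref{neck} applies to all $s \geq 0$ outside a set of measure at most $N+2N^2A$. On this set we use $|a_\theta(f,s)|\le CA$, where $\pm\theta\le C\omega$ on $Y$. With $L=1$ we see that the remaining $s$ contribute at least $-2NA$ to $T_\theta(f)$.

\smallskip
\emph{Proof of the claim.} Suppose that $(f_j,s_j)$ violates \eqref{neck} for $N=j$. Consider $h_j(z):=f_j(e^{-s_j/2}z)$ on $\{|z|<2\}$ and apply Theorem \ref{thmgromov}(b). The area of $h_j$ tends to zero on compact subsets of the punctured disc. Hence the limit is a constant $y$, and $S\subset\{0\}$. Set $\Gamma:=\Gamma_0$ if $0\in S$, and $\Gamma:=0$ otherwise. In the first case $\Gamma$ contains the limit points of $h_j(0)\in Y_0$. Thus $\theta\cdot\Gamma\ge0$ in both cases.

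Let $e_j:=a(f_j,s_j-1)-a(f_j,s_j+1)$. By Theorem \ref{thmgromov}(a) the loop $h_j|_{\partial\Delta}$ has length $O(\sqrt{e_j})$. In a chart at $y$ it therefore bounds a cone $D_j$ of area $O(e_j)$. Choose a neighbourhood $W$ of $\Gamma\cup\{y\}$ that deformation retracts onto this set. For large $j$, the integral cycle $h_j(\overline\Delta)-D_j$ lies in $W$. By Theorem \ref{thmgromov}(b) its class converges to $[\Gamma]$ in the finite-dimensional space $H_2(W,\R)$, so it equals $[\Gamma]$ for large $j$. Consequently
$$
a_\theta(f_j,s_j)=\theta\cdot\Gamma+\int_{D_j}\theta\ge-O(e_j).
$$
This contradicts $a_\theta(f_j,s_j)<-je_j$.
\end{proof}

\section{Reduction of the area, part 1}

Fix $c>0$ and set
$$
U:=\{\psi<c\},\qquad w:=1-\psi/c,\qquad g:=-\log w .
$$
The function $g\ge0$ is a psh exhaustion of $U$, and $dd^cg\le Cw^{-2}\omega$. For a disc $f$ in $U$ the means $M_s(g\circ f)$ increase as $s$ decreases, and we put
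$$
B(f):=\sup_{s>0}M_s(g\circ f)\in[0,\infty].
$$

\begin{theorem}\label{thmreduction}
For every $A>n+1$ there are constants $\Lambda\ge1$ and $C'$ with the following property. For every closed disc $\hat f$ in $U$ there is a closed disc $h$ in $U$ such that
$$
h(0)=\hat f(0),\qquad a(h)\le A,\qquad T_\theta(h)\le T_\theta(\hat f)+\Lambda B(\hat f)+C' .
$$
\end{theorem}

{\bf Convention.} In this section and the next, $C$ denotes constants that depend only on $(X,\omega,\psi,c)$. Constants that may also depend on the disc and on the parameters are denoted by $C_f$. We fix $C_0\ge1$ such that on $\overline U$ we have $\pm\theta\le C_0\omega$, and $C_0$ bounds the absolute value of the bisectional curvature.

\medskip
Let $G(z,\zeta)=\log\big|\frac{1-z\bar\zeta}{z-\zeta}\big|^2$ be the Green function of $\Delta$. For a disc $f$ with area measure $\nu=f^*\omega$ we consider the potential and the energy
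$$
P_f(z):=\int G(z,\zeta)\,d\nu(\zeta),\qquad I(f):=\int P_f\,d\nu .
$$
Note that $dd^cP_f=-\nu$ and $M_sP_f=T^s(f)$.

Fix $\Lambda\ge1$ and a closed disc $\hat f$ in $U$. Let $\sD$ be the set of discs $f$ in $U$ with $f(0)=\hat f(0)$ for which $B(f)$ and $I(f)$ are finite. Set $\Psi(t):=t/(1+t)$. For $\kappa,\delta\in(0,1]$ we define on $\sD$ the functional
\begin{equation}\label{functional}
J(f):=T_\theta(f)+\Lambda B(f)+\sum_{k\ge1}\frac{\Psi(T^k(f))}{k^2}+\kappa\, T(f)^2+\delta\big(a(f)+I(f)\big).
\end{equation}
All terms except the first are nonnegative, and the series is at most $2$.

\begin{proposition}\label{propextremal}
One can choose $\kappa$ and $\delta$ such that $J$ has a minimiser $f\in\sD$ with the following properties.
\begin{enumerate}[\rm (a)]
\item $T_\theta(f)+\Lambda B(f)\le T_\theta(\hat f)+\Lambda B(\hat f)+3$, \ $\kappa T(f)\le1+C_0$, \ and \ $\delta a(f)\le1$.
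\item For every $s>0$ we have $T^s(f)\le T^s_\rho(f)$ and $B(f)-B(f_s)\le C_0\,a(f)\,s$.
\item The map $f$ extends continuously to $\overline\Delta$. The function $P_f$ is bounded and tends to zero at $\partial\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Existence of a minimiser.} Let $\kappa,\delta$ be arbitrary. Since $T_\theta\ge-C_0T$, the functional is bounded below, and $T$, $B$, $a$, $I$ are bounded along a minimising sequence $(f_j)$. Apply Theorem \ref{thmgromov}(b) in $\overline U$. The energy is lower semicontinuous for weak convergence, and a measure with an atom in $\Delta$ has infinite energy. Hence $S=\emptyset$, and $f_j\to f$ locally uniformly with all derivatives. The subharmonic function $\psi\circ f\le c$ is smaller than $c$ at the origin, so $f(\Delta)\subset U$.

The functionals $T_\theta$, $T$ and $T^k$ are integrals against the weights $\log|z|^{-2}$ and $\min(k,\log|z|^{-2})$. These weights vanish on $\partial\Delta$ and the areas are bounded, so these functionals pass to the limit. The functionals $B$, $a$ and $I$ are lower semicontinuous. Thus $f\in\sD$ is a minimiser.

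\smallskip
\emph{Step 2: Choice of the parameters.} Let $E:=T_\theta(\hat f)+\Lambda B(\hat f)$. Fix $\kappa$ such that $\kappa T(\hat f)^2\le\frac12$ and $\kappa(|E|+3)\le1$. Let $\mu(\delta)$ be the minimum of $J$. It is nondecreasing in $\delta$ and bounded below, so $\mu(\delta)-\mu(\delta/2)\to0$ as $\delta\to0$. A minimiser $f$ for $\delta$ is a competitor for $\delta/2$, which gives
$$
\delta\big(a(f)+I(f)\big)\le2\big(\mu(\delta)-\mu(\delta/2)\big).
$$
Choose $\delta$ so small that the right hand side is at most $1$ and $\delta(a(\hat f)+I(\hat f))\le\frac12$. Then $J(f)\le J(\hat f)\le E+3$. In particular $\kappa T(f)^2\le|E|+3+C_0T(f)$, hence $(\kappa T(f))^2\le1+C_0\kappa T(f)$. This proves (a).

\smallskip
\emph{Step 3: Comparison with dilated discs.} Replacing $f$ by $f_s$ does not increase $T$ or $T^k$. It does not increase $I$ either, since the Green function of $\Delta_s$ is at most $G$. Thus $J(f)\le J(f_s)$ and \eqref{dilate} give
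\begin{equation}\label{compare}
0\le\Lambda\big(B(f)-B(f_s)\big)+\delta\big(a(f)-a(f,s)\big)\le-T^s_\theta(f)\le C_0\,a(f)\,s .
\end{equation}
Since $\theta=\omega-\rho$ and $\Lambda\ge1$, this proves (b).

\smallskip
\emph{Step 4: Boundary regularity.} By \eqref{compare} the area of $f$ on the disc of centre $z$ and radius $(1-|z|)/2$ is at most $C_f(1-|z|)$. Theorem \ref{thmgromov}(a) yields $|f'(z)|^2\le C_f(1-|z|)^{-1}$. Integrating along radii we see that $f$ extends continuously to $\overline\Delta$. The positive superharmonic function $\chi=(1-|z|^2)^{1/2}$ satisfies $-dd^c\chi\ge\frac14(1-|z|^2)^{-3/2}d\lambda$. Therefore $P_f\le C_f\chi$, and (c) follows.
\end{proof}

The boundary values of $f$ may lie on $\partial U$. The next estimate holds nevertheless, and it is essential that the coefficient of $B(f)$ does not depend on $\Lambda$.

\begin{proposition}\label{propkey}
The disc $f$ of Proposition \ref{propextremal} satisfies, for every integer $k\ge1$,
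$$
T^k_\rho(f)\le(n+1)k+2nB(f)+2n\log\big(k(1+T^k(f))\big)+n\log(C\Lambda).
$$
\end{proposition}

We prove this in Section \ref{sectionvariation}, and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thmreduction}]
Choose $\varepsilon\in(0,1)$ with $n+1+2\varepsilon\le(1-\varepsilon)A$, and set $\Lambda:=2nA/\varepsilon$. Let $f$ be given by Proposition \ref{propextremal}, and write $R_k:=T^k_\rho(f)$. By part (b) of that proposition, $0\le T^k(f)\le R_k$. Up to constants depending on $n$ and $\varepsilon$, we can bound $2n\log k$ by $\varepsilon k$ and $2n\log(1+R_k)$ by $\varepsilon R_k$. Hence Proposition \ref{propkey} gives
$$
(1-\varepsilon)R_k\le(n+1+\varepsilon)k+2nB(f)+C_1 ,
$$
where $C_1>0$ does not depend on $k$ or $\hat f$. We now take
$$
k:=\big\lceil(2nB(f)+C_1)/\varepsilon\big\rceil ,
$$
so that $R_k\le Ak$. The closed disc $h:=f_k$ has area at most $T^k(f)/k\le A$ by \eqref{dilate}. Moreover
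$$
T_\theta(h)=T_\theta(f)-T^k(f)+R_k\le T_\theta(f)+Ak\le T_\theta(f)+\Lambda B(f)+A(1+C_1/\varepsilon).
$$
We conclude by Proposition \ref{propextremal}(a).
\end{proof}

\section{Reduction of the area, part 2}\label{sectionvariation}

This section contains the proof of Proposition \ref{propkey}. We keep the minimiser $f$ and abbreviate $\nu=f^*\omega$, $P=P_f$ and $a=a(f)$. We denote by $\nabla$ the covariant derivative along $\partial/\partial z$ on $f^*T_X$.

\begin{proof}[Proof of Proposition \ref{propkey}]
\emph{Step 1: A frame that is unitary on the boundary.}
Since $f$ is continuous on $\overline\Delta$, its graph has a basis of Stein neighbourhoods in $\C\times X$ \cite[Thm.1.2]{For07}. On a small enough one the pull-back of $T_X$ is topologically trivial. By the Oka--Grauert principle it has a holomorphic frame $V_1,\dots,V_n$. Composing the flows of these vector fields we obtain a holomorphic map $\Phi(z,y,u)$ to $X$, defined for $(z,y)$ near the graph and for small $u\in\C^n$, such that
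$$
\Phi(z,y,0)=y,\qquad\frac{\partial\Phi}{\partial u_i}(z,y,0)=V_i(z,y).
$$

The Gram matrix of the vectors $V_i(z,f(z))$ is continuous and positive definite on $\overline\Delta$. By the Wiener--Masani theorem \cite{WM57}, its restriction to $\partial\Delta$ equals $H^*H$ almost everywhere, where $H$ and $H^{-1}$ are bounded holomorphic matrices on $\Delta$. We thus obtain a holomorphic frame $e_1,\dots,e_n$ of $f^*T_X$ whose Gram matrix is bounded, has bounded inverse, and has the identity as radial limit almost everywhere. These properties are preserved by a constant unitary change of frame.

We have $dd^c\log|e_j|^2\ge-C_0\nu$. So $\log|e_j|^2-C_0P$ is a bounded subharmonic function with radial limits zero almost everywhere, and is therefore nonpositive. The same applies to the dual frame. Since $|e_j||e_j^*|\ge1$, we get
\begin{equation}\label{framebound}
-C_0P\le\log|e_j|^2\le C_0P .
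\end{equation}
The function $\log|e_1\wedge\dots\wedge e_n|^2$ is also bounded with radial limits zero, and its $dd^c$ is $-f^*\rho$. By \eqref{jensen} and Hadamard's inequality,
\begin{equation}\label{hadamard}
T^k_\rho(f)=M_k\log|e_1\wedge\dots\wedge e_n|^2\le\sum_jM_k\log|e_j|^2 .
\end{equation}

\smallskip
\emph{Step 2: The test sections.}
Let $\tilde g$ be the least harmonic majorant of $g\circ f$. It exists, and $\tilde g(0)=B(f)$. The difference $Q:=\tilde g-g\circ f\ge0$ satisfies
\begin{equation}\label{meanQ}
M_sQ=B(f)-B(f_s)\le C_0\,a\,s
\end{equation}
by Proposition \ref{propextremal}(b). Let $\sigma$ be a holomorphic function on $\Delta$ with $|\sigma|=e^{-\tilde g}$. We call \emph{test section} any section
$$
\xi=p\,\sigma\,e_j,\qquad p=p_1z+p_2z^2,\quad|p_1|^2+|p_2|^2=1,
$$
where $e_j$ belongs to a frame as in Step 1. Set $v:=|p|^2(w\circ f)^2$. This function is continuous on $\overline\Delta$, with $0\le v\le2$, and
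$$
|\xi|^2=v\,e^{-2Q}|e_j|^2 .
$$
From \eqref{framebound} and $e^{-t}\ge1-t$ we deduce
\begin{equation}\label{xibound}
v-2(2Q+C_0P)\le|\xi|^2\le v\,e^{C_0P}.
\end{equation}
In particular $|\xi|\le C_f\,w\circ f$. Moreover $M_s\big||\xi|^2-v\big|\to0$ as $s\to0$, so we may set $M_0|\xi|^2:=M_0v\le2$.

The function $w^2$ is smooth on all of $X$, so $|dd^cv|\le C(d\lambda+\nu)$. By \eqref{jensen} this gives $M_0v-M_sv\le C(1+a)s$. Together with \eqref{meanQ}, \eqref{xibound} and $M_sP\le as$ we obtain
\begin{equation}\label{flux}
M_0|\xi|^2-M_s|\xi|^2\le C(1+a)\,s .
\end{equation}
Since $\xi$ is holomorphic, the measure $dd^c|\xi|^2$ differs from $|\nabla\xi|^2d\lambda$ by at most $C_0|\xi|^2\nu\le C_f\nu$. We divide \eqref{flux} by $s$, use \eqref{jensen} and let $s\to0$. This shows that $\nabla\xi\in L^2(\Delta)$ and
\begin{equation}\label{totalmass}
\int_\Delta dd^c|\xi|^2\le C(1+a).
\end{equation}
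Let $\tilde v\le2$ be the harmonic extension of $v|_{\partial\Delta}$. The Riesz representation formula gives
\begin{equation}\label{riesz}
\int G(z,\cdot)\,dd^c|\xi|^2=\tilde v(z)-|\xi(z)|^2 .
\end{equation}
It follows that the measure
$$
\nu':=(1+|f'|^2+|\nabla\xi|^2)\,d\lambda
$$
has finite mass and bounded Green potential, hence finite energy.

\smallskip
\emph{Step 3: A family of competitors.}
Write a test section as $\xi=\sum b_i(z)V_i(z,f(z))$. Then $b=(b_1,\dots,b_n)$ is holomorphic, $b(0)=0$, and
$$
|b|\le C_f\,w\circ f,\qquad|b'|\le C_f(1+|f'|+|\nabla\xi|).
$$
For small $t\in\C$ we define
$$
f^t(z):=\Phi\big(z,f(z),t\,b(z)\big).
$$
Then $f^t(0)=f(0)$ and $\partial_tf^t|_{t=0}=\xi$. The derivatives of $w\circ f^t$ of order one to three in $(t,\bar t)$ are bounded by $C_f|b|\le C_f\,w\circ f$. So for small $t$ we have $w\circ f^t\ge\frac12w\circ f$. Thus $f^t$ maps $\Delta$ to $U$, and $B(f^t)<\infty$. It also follows that the derivatives of $g\circ f^t$ of order one to three in $(t,\bar t)$ are bounded by $C_f$ on $\Delta$.

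For $\eta\in\{\omega,\theta\}$, the measure $(f^t)^*\eta$ and its derivatives of order at most three in $(t,\bar t)$ are dominated by $C_f\nu'$. Hence $f^t\in\sD$. By dominated convergence, all terms of $J(f^t)$ other than $B$ are of class $C^2$ in $t$, and can be differentiated under the integral and summation signs. Using local potentials of $\eta$ and $\omega$ one finds at $t=0$
\begin{equation}\label{variation}
\partial_t\partial_{\bar t}\,(f^t)^*\eta=dd^c\big(\eta(\xi)\big),\qquad
\dot\nu:=\partial_t\,(f^t)^*\omega=\partial_z\langle\xi,f'\rangle\,d\lambda .
\end{equation}
In particular
$$
\ell(\xi):=\partial_tT(f^t)|_{t=0}=\int_\Delta\log|z|^{-2}\,\partial_z\langle\xi,f'\rangle\,d\lambda
$$
is a complex linear form on the span of the test sections.

\smallskip
\emph{Step 4: The second variation.}
For a functional $F$ we set
$$
\sL F:=\limsup_{r\to0}\frac1{r^2}\Big(\frac1{2\pi}\int_0^{2\pi}F\big(f^{re^{i\vartheta}}\big)\,d\vartheta-F(f)\Big).
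$$
If $F(f^t)$ is of class $C^2$, this is $\partial_t\partial_{\bar t}F(f^t)$ at $t=0$. Since $f$ is a minimiser we have $\sL J\ge0$. Suppose that $\ell(\xi)=0$. We estimate the terms of \eqref{functional} one by one.

(i) By \eqref{variation}, \eqref{jensen} and $\xi(0)=0$ we have $\sL T_\eta=\lim_{s\to0}M_s\eta(\xi)$. So $\sL T_\theta\le2C_0$ and $\sL T\le2$. Since $\ell(\xi)=0$, we get
$$
\sL\big(\kappa T(\cdot)^2\big)=2\kappa T(f)\,\sL T\le4(1+C_0).
$$

(ii) By \eqref{xibound} we have $(dd^cg)(\xi)\le C|\xi|^2/(w\circ f)^2\le Ce^{C_0P}$. Hence the mean of $g\circ f^t$ over $|t|=r$ is at most
$$
g\circ f+Ce^{C_0P}r^2+C_fr^3 .
$$
We apply $M_s$ and let $s\to0$, using monotone convergence and the fact that $P$ tends to zero at $\partial\Delta$. This gives $\sL B\le C$.

(iii) We have $\sL T^k=M_0|\xi|^2-M_k|\xi|^2$. Since $\Psi$ is increasing and concave,
$$
\sL\,\Psi(T^k)\le\frac{2-M_k|\xi|^2}{(1+T^k(f))^2}.
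$$

(iv) By \eqref{totalmass} we have $\sL a\le C(1+a)$.

(v) For the energy, \eqref{variation} and \eqref{riesz} give
$$
\sL I=2\int(\tilde v-|\xi|^2)\,d\nu+2\iint G\,d\dot\nu\,d\overline{\dot\nu}.
$$
The last double integral is the square of the norm of $\dot\nu$ in the dual of $W^{1,2}_0(\Delta)$. In other words, it is the supremum of $|\int\chi\,d\dot\nu|^2$ over all $\chi\in C^\infty_c(\Delta,\C)$ with $\int|\partial_z\chi|^2d\lambda\le1$. An integration by parts bounds it by
$$
\int|\langle\xi,f'\rangle|^2d\lambda\le\int|\xi|^2d\nu .
$$
Hence $\sL I\le2\int\tilde v\,d\nu\le4a$.

Since $\delta\le1$ and $\delta a\le1$, the terms (iv) and (v) contribute at most $C$ to $\sL J$. Adding everything up we obtain
$$
0\le\sL J\le C\Lambda-\sum_{k\ge1}\frac{M_k|\xi|^2}{k^2(1+T^k(f))^2}.
$$
By the concavity of the logarithm, every test section with $\ell(\xi)=0$ therefore satisfies
\begin{equation}\label{onesection}
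M_k\log|\xi|^2\le\log(C\Lambda)+2\log\big(k(1+T^k(f))\big)\qquad\text{for all }k\ge1 .
\end{equation}

\smallskip
\emph{Step 5: Conclusion.}
After a constant unitary change of frame we have $\ell(z\sigma e_j)=0$ for $j\ge2$. We set $\xi_j:=z\sigma e_j$ for these $j$. Next we choose $p=p_1z+p_2z^2$ with $|p_1|^2+|p_2|^2=1$ such that $\xi_1:=p\sigma e_1$ satisfies $\ell(\xi_1)=0$. We have
$$
M_k\log|z|^2=-k,\qquad M_k\log|\sigma|^2=-2B(f),
$$
$$
M_k\log|p|^2=-k+\log\max\big(|p_1|^2,e^{-k}|p_2|^2\big)\ge-2k-\log2 .
$$
Together with \eqref{hadamard} this yields
$$
\sum_{j=1}^nM_k\log|\xi_j|^2\ge T^k_\rho(f)-(n+1)k-2nB(f)-\log2 .
$$
The proposition follows by applying \eqref{onesection} to $\xi_1,\dots,\xi_n$.
\end{proof}

\section{Proof of the main theorem}

We will construct potentials on the sublevel sets of $\psi$. The following elementary lemma patches them together.

\begin{lemma}\label{lemglue}
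For $j\ge0$ let $u_j$ be $\theta$-psh on $\{\psi<j+3\}$. Suppose that there are constants $C_j \geq 0$ with $u_j-C_j\le u_{j+1}\le u_j+C_j$ on $X_{j+2}$. Then there are nondecreasing affine functions $l_j$ and a $\theta$-psh function on $X$ which is locally the maximum of finitely many of the functions $u_j+l_j\circ\psi$.
\end{lemma}

\begin{proof}
Set $l_0:=0$, $l_{j+1}(t):=l_j(t)+C_j(2t-2j-1)$ and $v_j:=u_j+l_j\circ\psi$. Then $v_{j+1}\le v_j$ on $\{\psi\le j\}$, and $v_{j+1}\ge v_j$ on $\{j+1\le\psi\le j+2\}$. Consider the function
$$
x \mapsto \sup\{v_j(x)\mid\psi(x)<j+2\}.
$$
If $j$ is the smallest index that occurs at $x$, this function equals $\max(v_j,v_{j+1},v_{j+2})$ near $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmformula}]
\emph{Step 1: The upper bound.} If $v$ is $\theta$-psh on $X$, then \eqref{submean} gives, for every $A>0$,
\begin{equation}\label{upper}
v\le m_A+\sup_{X_{c+1}}v\qquad\text{on }X_c .
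\end{equation}
So if $K_X+\omega$ contains a closed positive current, then $m_A\not\equiv-\infty$ for every $A$.

\smallskip
\emph{Step 2: Envelopes on sublevel sets.} Fix $A>n+1$ and $c>2$. Let $U$, $g$ and $\Lambda$ be as in Theorem \ref{thmreduction}, and define on $U$
$$
\varphi_c(x):=\inf\{T_\theta(f)+\Lambda B(f)\mid f\text{ is a closed disc in }U,\ f(0)=x\}.
$$
By \eqref{jensen}, the function $\varphi_c-\Lambda g$ is the envelope associated with the form
$$
\theta+\Lambda dd^cg=(\theta+C_0\omega+\Lambda dd^cg)-C_0\omega .
$$
By Theorem \ref{thmenvelope}, on each component of $U$ the function $\varphi_c$ is $\theta$-psh or identically $-\infty$.

Given a closed disc in $U$, let $h$ be the disc provided by Theorem \ref{thmreduction}. Let $s_0$ be given by the last statement of Lemma \ref{lemshrink} for $Y=\overline U$. Then $h_{s_0}$ is admissible in the definition of $m_A$, and $T_\theta(h_{s_0})\le T_\theta(h)+C_0As_0$. Conversely, if $x\in X_{c-2}$, every disc $f$ that is admissible for $m_A(x)$ lies in $X_{c-1}$, so $B(f)\le\log c$. We obtain
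\begin{equation}\label{twosided}
m_A-C'-C_0As_0\le\varphi_c\le m_A+\Lambda\log c\qquad\text{on }X_{c-2}.
\end{equation}

\smallskip
\emph{Step 3: Gluing.} Suppose that $m_A(x_0)>-\infty$ for some $x_0$. Every compact subset of $X$ lies, for large $c$, in $X_{c-2}$ and in the component of $\{\psi<c\}$ containing $x_0$. On this component $\varphi_c$ is $\theta$-psh by \eqref{twosided}. Hence $m_A$ is finite almost everywhere on $X$.

By \eqref{twosided} again, each $u_j:=\varphi_{j+5}$ is $\theta$-psh on $\{\psi<j+3\}$ and differs there from $m_A$ by a bounded amount. Lemma \ref{lemglue} yields a $\theta$-psh function $\varphi^A$ on $X$ that satisfies the inequalities in (a) for this $A$. In particular $K_X+\omega$ contains a closed positive current.

By Step 1 the construction now applies to every $A>n+1$. By \eqref{upper} the functions $\varphi^A$ differ from each other by locally bounded amounts. Any one of them can be taken as $\varphi$, and this proves (a).

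\smallskip
\emph{Step 4: Locality.} Let $v$ be $\theta$-psh near $F_x$, and let $W$ be a neighbourhood of $F_x$ that is relatively compact in the domain of $v$. Set $Y:=X_{\psi(x)+2}$ and choose $A>n+1$ as in \eqref{gap}. Take $V$ and $s_0$ as in Lemma \ref{lemshrink}, with $V\subset X_{\psi(x)+1}$. If $y\in V$ and $f$ is admissible for $m_A(y)$, then $f_{s_0}$ is a closed disc in $W$. So \eqref{submean} gives
$$
v(y)\le T_\theta(f_{s_0})+\sup_Wv\le T_\theta(f)+O(1).
$$
Thus $v\le m_A+O(1)$ on $V$, and (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We have already seen that $\Sigma$ is closed. Let $x\notin\Sigma$, and let $Y_0\subset X_{\psi(x)+1}$ be a compact neighbourhood of $x$ disjoint from $\Sigma$. Set $Y:=X_{\psi(x)+2}$ and choose $A>n+1$ as in \eqref{gap}. Then the hypothesis of Proposition \ref{propbounded} holds, so $m_A$ is bounded on $Y_0$. In particular the function $\varphi$ of Theorem \ref{thmformula} exists. Since part (a) of that theorem holds for all $A>n+1$, the function $\varphi$ is bounded near every point of $X \setminus \Sigma$.
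\end{proof}

\begin{proof}[Proof of Corollary \ref{corbdpp}]
(a) If $X$ is not uniruled, Theorem \ref{thmmain} applied to $\varepsilon\omega$ gives a closed positive current in $K_X+\varepsilon\omega$ for every $\varepsilon>0$.

Suppose that $X$ is uniruled. The space of nonconstant maps $\PP^1\to X$ is a countable union of complex manifolds. By Sard's theorem the evaluation map of one of them is submersive at some point $(h,z)$. Then $h^*T_X$ is generically generated by global sections and contains $T_{\PP^1}$, so $K_X\cdot h_*\PP^1\le-2$. The curves close to $h$ stay in a fixed compact set and cover an open set. Given a positive current in $K_X+\varepsilon\omega$ near this compact set, one of these curves is not contained in its polar set. Hence $(K_X+\varepsilon\omega)\cdot h_*\PP^1\ge0$, which is false for small $\varepsilon$.

(b) Let $0<t<-K_X\cdot C/\omega\cdot C$. The potentials of any positive current in $K_X+t\omega$ are identically $-\infty$ on $C$. By Theorem \ref{thmmain}, the curve $C$ is contained in the set $\Sigma$ associated with $t\omega$. So every point of $C$ lies on a rational curve of area at most $(n+1)/t$. These curves lie in one level set of $\psi$, and we conclude by Theorem \ref{thmgromov}(c).
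\end{proof}

\begin{proof}[Proof of Corollary \ref{corkaehler}]
(a) The hypothesis implies that $\Sigma=\emptyset$, so Theorem \ref{thmmain} gives a locally bounded $\theta$-psh function. On a relatively compact open set it is a decreasing limit of smooth $(\theta+\varepsilon_j\omega)$-psh functions with $\varepsilon_j\to0$ \cite[Thm.2]{BK07}. Thus $\alpha$ is nef.

(b) Let $V\Subset X$. Choose $c$ such that one component $X'$ of $\{\psi<c\}$ contains $\overline V$ and a point outside $Z$. The manifold $X'$ is weakly pseudoconvex. Let $\Gamma\subset X'$ be a connected rational cycle with
$$
(1-\varepsilon)\,\omega\cdot\Gamma\le n+1,\qquad(\alpha-\varepsilon\omega)\cdot\Gamma<0 .
$$
If $\varepsilon>0$ is small enough, depending only on $c$, Theorem \ref{thmgromov}(c) shows that $\omega\cdot\Gamma\le n+1$ and $\alpha\cdot\Gamma\le0$. By hypothesis all components of $\Gamma$ are then $\alpha$-trivial, so $\Gamma\subset Z$. Theorem \ref{thmmain} for $(X',(1-\varepsilon)\omega)$ gives a $(\theta-\varepsilon\omega)$-psh function that is locally bounded outside $Z$.

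(c) By (b) and \cite[Thm.2]{BK07} there are smooth functions $u_j$ on $\{\psi<j+3\}$ with $\theta+dd^cu_j>0$. Lemma \ref{lemglue} gives a continuous strictly $\theta$-psh function on $X$. Richberg's theorem \cite[I.5.21]{Dem} turns it into a smooth one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcone}]
\emph{Step 1: A supporting class.} The rational curves $C\subset X_c$ with $(K_X+\omega)\cdot C<0$ and $-K_X\cdot C\le n+1$ have area less than $n+1$. So they represent finitely many classes $[C_i]$. Let $N$ be the right hand side of the formula in the statement. The slice
$$
S:=\{\gamma\in\NA(X_c)\mid\omega\cdot\gamma=1\}
$$
is compact and convex, and so is $N\cap S$.

Suppose that $N\cap S\ne S$. By the Hahn--Banach theorem, and after adding a multiple of $\omega$, we find a closed real $(1,1)$-form $\eta$ with $\min_S\eta=0$ and $\eta>0$ on $N\cap S$. On $S\cap\eta^\perp$ we have $K_X+\omega<0$, that is $\rho>1$. After multiplying $\eta$ by a large constant we can thus assume that
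$$
\eta+\rho>\tfrac12\ \text{ on }S,\qquad\eta>1\ \text{ on }N\cap S.
$$
Fix $0<\varepsilon<\frac1{4(n+1)}$ and set $\beta:=\eta+\rho-\varepsilon\omega$. Then $\beta>\frac14$ on $S$.

\smallskip
\emph{Step 2: The class of $\beta$ is K\"ahler near $X_c$.} This is the duality argument of \cite{HL83}. Let $\mathcal P$ be the compact convex set of all positive currents $R$ of bidimension $(1,1)$ supported in $X_c$ with $R(\omega)=1$. The minimax theorem gives
$$
\sup_{\chi\in C^\infty(X,\R)}\ \min_{R\in\mathcal P}R(\beta+dd^c\chi)=\min_{R\in\mathcal P}\ \sup_\chi R(\beta+dd^c\chi)=\min_S\beta>0 .
$$
Testing on currents supported at one point, we see that some $\omega':=\beta+dd^c\chi$ is positive on $X_c$. It is then a K\"ahler form on $\{\psi<c'\}$ for all $c'>c$ close to $c$.

\smallskip
\emph{Step 3: Conclusion.} The class $K_X+\omega'$ is represented by $\eta-\varepsilon\omega$, which is negative on some element of $S$. So it is not nef on some component of $\{\psi<c'\}$. By Corollary \ref{corkaehler}(a) there is a rational curve $C\subset\{\psi<c'\}$ with
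$$
\omega'\cdot C\le n+1,\qquad(\eta-\varepsilon\omega)\cdot C<0 .
$$
We let $c'$ tend to $c$, apply Theorem \ref{thmgromov}(c) and choose a suitable component of the limit cycle. In this way we obtain such a curve $C$ in $X_c$. Since $\beta>\frac14$ on $S$ we have $\omega\cdot C\le4(n+1)$, and since $\eta\cdot C\ge0$ we get
$$
-K_X\cdot C\le\omega'\cdot C+\varepsilon\,\omega\cdot C<n+2 .
$$
Thus $-K_X\cdot C\le n+1$. On the other hand $\eta\cdot C<\varepsilon\,\omega\cdot C$ shows that $[C]\notin N$, and in particular that $(K_X+\omega)\cdot C<0$. But then $[C]$ is one of the classes $[C_i]\in N$, a contradiction.
\end{proof}

\end{document}
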